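\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ramp}{{\rm ramp}}
\newcommand{\plat}{{\rm plat}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Semiconjugacy of minimal diffeomorphisms on the torus has maximal complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that semiconjugacy of minimal area-preserving real-analytic diffeomorphisms of the two-torus is a complete analytic quasi-order. We also prove that every orbit equivalence relation of an abelian Polish group is Borel reducible to their topological conjugacy.
\end{abstract}

\maketitle

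\section{Introduction}

Let $f$ and $g$ be homeomorphisms of a compact metric space. A \textbf{factor map}, or \textbf{semiconjugacy}, from $g$ to $f$ is a continuous surjection $\Phi$ with $\Phi g=f\Phi$. If one exists, we call $f$ a \textbf{factor} of $g$ and write $f\preceq g$. The two maps are \textbf{conjugate} if $\Phi$ can be taken to be a homeomorphism, and \textbf{weakly conjugate} if each is a factor of the other. A homeomorphism is \textbf{minimal} if all its orbits are dense.

On the circle, all these relations are read off from the rotation number.

\begin{theorem}
{\rm (Poincar\'e)} An orientation-preserving circle homeomorphism with irrational rotation number has the corresponding rotation as a factor. If it is minimal, it is conjugate to that rotation.
\end{theorem}

Hence two minimal circle homeomorphisms are weakly conjugate exactly when their rotation numbers agree up to sign. Part of this theory survives on $\T^2$. J\"ager \cite{Jager} showed that an area-preserving totally irrational pseudo-rotation with bounded mean motion has a minimal translation as a factor. Such a map need not be conjugate to a translation, even if it is minimal and smooth \cite{WZ} or real-analytic \cite{WY}. We measure how far these maps are from being classifiable.

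Let $R$ and $R'$ be binary relations on standard Borel spaces. A \textbf{Borel reduction} from $R$ to $R'$ is a Borel map $\vartheta$ such that $xRy$ if and only if $\vartheta(x)R'\vartheta(y)$. A \textbf{quasi-order} is a reflexive transitive relation. An analytic quasi-order is \textbf{complete} if every analytic quasi-order is Borel reducible to it. \textbf{Complete analytic equivalence relations} are defined in the same way \cite{LR}. Isomorphism of separable Banach spaces is an example \cite{FLR}. Such relations lie strictly above all \textbf{orbit equivalence relations}, those induced by Borel actions of Polish groups. A relation reducible to an orbit equivalence relation of $S_\infty$ is \textbf{classifiable by countable structures}.

When the phase space need not be a manifold, conjugacy of minimal systems is now well understood. On the Cantor set it is not Borel \cite{DGKKK}, and it is complete among $S_\infty$ actions \cite{Dai1}. On arbitrary compact metric spaces it is a complete orbit equivalence relation \cite{Dai2}. Less is known on surfaces, where Foreman and Weiss \cite[Problem 2]{FW} singled out the minimal case of Smale's classification problem. Peng reduced $E_0$ to conjugacy of minimal diffeomorphisms of $\T^2$ \cite{Peng1}. He then reduced the orbit relation of $c_0$ on $\R^\omega$ to conjugacy of minimal \emph{homeomorphisms} of $\T^2$, which is therefore not classifiable by countable structures \cite{Peng2}.

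Let $\mathcal M$ be the class of minimal, uniquely ergodic, area-preserving real-analytic diffeomorphisms of $\T^2$, with the $C^\infty$ topology. Our main result gives the exact complexity of semiconjugacy.

\begin{theorem}\label{main}
For every analytic quasi-order $R$ on $2^\omega$ there is a continuous map $x\mapsto F_x$ into $\mathcal M$ such that
$$xRy\iff F_x\preceq F_y.$$
\end{theorem}

The relation $\preceq$ is analytic, as it is defined by an existential quantifier over $C(\T^2,\T^2)$. So it is a complete analytic quasi-order on the minimal maps of the torus in every regularity from $C^0$ to $C^\omega$.

\begin{corollary}
Weak conjugacy on $\mathcal M$ is a complete analytic equivalence relation. It has a class which is not Borel, and it is not Borel reducible to any orbit equivalence relation.
\end{corollary}

For the last sentence, recall that some analytic equivalence relations have a non-Borel class, while orbits of Borel actions are Borel \cite{BK}. Our second result concerns conjugacy itself.

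\begin{theorem}\label{abelian}
Every orbit equivalence relation of an abelian Polish group is Borel reducible to topological conjugacy on $\mathcal M$.
\end{theorem}

The group $c_0$ gives the theorem of \cite{Peng2} for real-analytic maps. Since abelian Polish groups also have non-Borel orbit relations \cite{Solecki}, the relation in the problem of Foreman and Weiss is neither classifiable by countable structures nor Borel. Theorem \ref{abelian} is a lower bound: we do not determine the exact degree of conjugacy.

In each of the two theorems, all the diffeomorphisms are extensions of one fixed translation, by factor maps which are homotopic to the identity and are measure isomorphisms. Thus rotation vectors and ergodic theory do not tell them apart.

We use the Approximation by Conjugation method of Anosov and Katok \cite{AK}, with conjugacies whose inverses converge; the closest earlier constructions are those of \cite{WZ,WY}. The approximation of Hamiltonian maps by shears appears in \cite{BT}. Joinings of almost one-to-one extensions, which we use in Section \ref{sec:qo}, were used on the Cantor set to obtain non-invertible endomorphisms \cite{Matui}.

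\subsection{Outline of the paper}
Section \ref{sec:con} attaches a sequence of conjugacies to a combinatorial object called a pattern. Section \ref{sec:lim} shows that the limit exists and has a real-analytic model. Section \ref{sec:sing} studies its fibers over the translation. Theorems \ref{main} and \ref{abelian} are proved in Sections \ref{sec:qo} and \ref{sec:ab}.

\section{Preliminaries}

We give $\T^2=\R^2/\Z^2$ the metric $d$ induced by the maximum norm, and also write $d$ for the uniform distance between maps. We put $T_t(x)=x+t$. For $n\geq0$, let $e_n=(1,0)$ if $n$ is odd and $e_n=(0,1)$ if $n$ is even. On a circle $\R/B\Z$ with $B$ a positive integer, $|b-b'|$ is the usual distance and $\|b\|$ is the distance from $b$ to $\Z/B\Z$.

We need the following normal form.

\begin{theorem}\label{normal}
{\rm (Louveau and Rosendal \cite[Theorem 2.4]{LR})} Let $R$ be an analytic quasi-order on $2^\omega$. There is a set $\mathcal T\subset\bigcup_m 2^m\times2^m\times\omega^m$ such that:
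\begin{itemize}
\item[(i)] $xRy$ if and only if there is $\beta\in\omega^\omega$ with $(x|m,y|m,\beta|m)\in\mathcal T$ for all $m$;
\item[(ii)] $(u,u,s)\in\mathcal T$ whenever $u$ and $s$ have the same length;
\item[(iii)] if $(u,v,s)\in\mathcal T$ and $(v,w,s')\in\mathcal T$, then $(u,w,s+s')\in\mathcal T$.
\end{itemize}
\end{theorem}

\subsection{How can a translation carry a witness?}
Every factor map between two of our systems covers a translation of $\T^2$. We expand this translation in rapidly decreasing scales and read one digit at each scale. The digits can be prescribed independently, so one translation can store an arbitrary $\beta\in\Z^\omega$. Translations commute, but this is no loss: by (iii), the witnesses for an analytic quasi-order may be composed by addition.

\section{The construction}\label{sec:con}

Put $\delta=10^{-4}$ and $r=10\delta$. A \textbf{bump} is an odd $1$-Lipschitz function on $\R$ which vanishes outside $[-r,r]$. For $v\in[0,\delta]$, two bumps are defined by their values on $[0,r]$:
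$$\ramp_v(b)=\max(0,\min(b-v,r-b)),\qquad \plat_v(b)=\min(b,r-b,v).$$
Note that $\ramp_v(b)=b-v$ for $b\in[\delta,5\delta]$.

Fix positive integers $B_n$ ($n\geq0$) and nonempty finite sets $\mathcal B_n$ of bumps ($n\geq1$). They will be specified in Sections \ref{sec:qo} and \ref{sec:ab}. The elements of $Z_n=\Z/B_n\Z$ are called \textbf{symbols}. A \textbf{pattern} $\varphi$ assigns a bump $\varphi_n[c,c']\in\mathcal B_n$ to each $n\geq1$ and $(c,c')\in Z_{n-1}\times Z_n$. The patterns form a compact product space. For $b\in\R/B_n\Z$ we put
$$\varphi_n(c,b)=\varphi_n[c,c'](b-c')\ \text{ if }|b-c'|\leq r,\qquad \varphi_n(c,b)=0\ \text{ if }\|b\|>r.$$
This function is $1$-Lipschitz in $b$ and bounded by $r$.

\subsection{Scales and digits}
In Section \ref{sec:lim} we choose integers $1=q_0<q_1<\cdots$ and constants $1=L_0\leq L_1\leq\cdots$. Writing $Q_n=q_nB_n$ and $w_n=1/Q_n$, we will have
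\begin{equation}\label{growth}
Q_n\mid q_{n+1},\qquad \eps_{n+1}:=Q_n/q_{n+1}\leq 10^{-n-10}/L_n.
\end{equation}
In particular $w_n\leq1/q_n\leq\eps_n$, and $\sum L_{n-1}/q_n<\infty$. The $n$-th \textbf{digit} of $x\in\T^2$ is
$$\chi_n(x)=Q_n\,x\cdot e_n\in\R/B_n\Z.$$
The map $(\chi_{n-1},\chi_n)$ is a covering homomorphism. Its kernel $\Lambda_n$ is generated by $e_{n-1}/q_{n-1}$ and $e_n/q_n$, so $\Lambda_n\subset\Lambda_{n+1}$. Moving $x$ by at most $1/q_n$ changes $\chi_{n-1}(x)$ by at most $\eps_n$.

Digits can be prescribed. Given $a_n\in\R/B_n\Z$, choose $s_n\in[0,1/q_n)$ successively so that $x_N=\sum_{n\leq N}s_ne_n$ has $N$-th digit $a_N$. Then
\begin{equation}\label{digits}
\chi_N(x_N)=a_N,\qquad |\chi_{n-1}(x_N)-a_{n-1}|\leq2\eps_n\quad(1\leq n\leq N).
\end{equation}
The inequalities also hold for $\lim x_N$.

\subsection{Construction of the conjugacies}
Fix a smooth $\kappa:\R\to[0,1]$ which equals $1$ on $[-11r,11r]$ and $0$ outside $[-12r,12r]$. Let $\varphi$ be a pattern and $n\geq1$. Use $(a,b)=(\chi_{n-1},\chi_n)$ as local coordinates on $\T^2$. A \textbf{box} of type $(c,c')\in Z_{n-1}\times Z_n$ is a component of
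$$\{|a-c|\leq12r,\ |b-c'|\leq r\}.$$
Distinct boxes are disjoint. Let $K=0$ outside the boxes, and on a box of type $(c,c')$ let
$$K(a,b)=\kappa(a-c)\int_{-r}^{b-c'}\varphi_n[c,c'](s)\,ds.$$
Since bumps are odd, $K$ has a Lipschitz gradient. Let $h_n$ be the time-one map of $\dot a=\partial_bK$, $\dot b=-\partial_aK$. The following properties are immediate.
\begin{enumerate}
\item $h_n$ is bi-Lipschitz, preserves area, and commutes with the translations in $\Lambda_n$.
\item $h_n$ preserves each box, and is the identity outside the boxes whose bump is nonzero.
\item $h_n$ moves points by at most $rw_{n-1}$ along $e_{n-1}$ and at most $2rw_n$ along $e_n$.
\item If $|\chi_{n-1}(x)-c|\leq10r$ with $c\in Z_{n-1}$, then $\chi_{n-1}(h_nx)=\chi_{n-1}(x)+\varphi_n(c,\chi_n(x))$.
\end{enumerate}
Put $h_{n,N}=h_{n+1}\circ\cdots\circ h_N$, with $h_{N,N}={\rm id}$, and $H_N=h_{0,N}$. We add the pattern as a superscript when necessary. By (3),
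\begin{equation}\label{tail}
d(h_{n,N},{\rm id})\leq2rw_n.
\end{equation}
Fix $x$ and $N$, and write $A_n=\chi_n(h_{n,N}x)$. Applying (4) to $h_{n,N}x$ gives, for $1\leq n\leq N$ and $c\in Z_{n-1}$,
\begin{equation}\label{rec}
|\chi_{n-1}(x)-c|\leq9r\ \Longrightarrow\ |A_{n-1}-\chi_{n-1}(x)-\varphi_n(c,A_n)|\leq\eps_n.
\end{equation}

\section{Existence of the limit}\label{sec:lim}

Let $\mathcal E_n$ be the group generated by the shears $x\mapsto x+P(\nu\cdot x)\nu^\perp$. Here $P$ is a real trigonometric polynomial of period $1$, and $\nu\in\Z^2$ satisfies $\nu\cdot\lambda\in\Z$ for all $\lambda\in\Lambda_n$. The elements of $\mathcal E_n$ preserve area. They are given by biholomorphisms of $\mathbb C^2$ commuting with the translations by $e_{n-1}/q_{n-1}$ and $e_n/q_n$.

\begin{lemma}\label{shears}
The map $h_n$ is a uniform limit of elements of $\mathcal E_n$.
\end{lemma}
\begin{proof}
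It is the time-one map of a $\Lambda_n$-invariant Hamiltonian with Lipschitz gradient. The Fej\'er means of this Hamiltonian converge to it in $C^1$, so their time-one maps converge uniformly to $h_n$ by Gronwall's inequality. Each Fej\'er mean is a finite sum of functions $P(\nu\cdot x)$ with $\nu$ as above, and the flow of such a function consists of shears. The Lie--Trotter product formula finishes the proof.
\end{proof}

Put $\rho_n=\sum_{i=1}^ne_i/q_i$ and $\rho=\lim\rho_n$.

\begin{theorem}\label{limit}
The numbers $q_n$ and $L_n$ can be chosen so that \eqref{growth} holds, $T_\rho$ is minimal, and for every pattern $\varphi$:
\begin{itemize}
\item[(a)] $H_n$ and $H_n^{-1}$ are $L_n$-Lipschitz;
\item[(b)] $H_nT_{\rho_{n+1}}H_n^{-1}$ converges uniformly to an area-preserving homeomorphism $f_\varphi$;
\item[(c)] $H_n^{-1}$ converges uniformly to a factor map $\pi_\varphi$ from $f_\varphi$ to $T_\rho$, and $d(\pi_\varphi H_n,{\rm id})\leq2rw_n$;
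\item[(d)] $f_\varphi$ is conjugate to an area-preserving real-analytic diffeomorphism $F_\varphi$, which depends continuously on $\varphi$.
\end{itemize}
\end{theorem}
\begin{proof}
Choose $q_1$ satisfying \eqref{growth}, and put $F_0=T_{\rho_1}$. Suppose $q_0,\dots,q_n$ and $L_{n-1}$ are chosen. There are finitely many possibilities for $h_n$. For each of them fix $\tilde h_n\in\mathcal E_n$ with $d(\tilde h_n,h_n)\leq2^{-n}/L_{n-1}$, and put $\tilde H_n=\tilde h_1\cdots\tilde h_n$. Let $L_n\geq L_{n-1}$ bound the Lipschitz constants of all the finitely many maps $H_n^{\pm1}$ and $\tilde H_n$.

Put $F_n=\tilde H_nT_{\rho_{n+1}}\tilde H_n^{-1}$. Since $\tilde h_n$ commutes with $T_{\rho_n}$, we have $F_{n-1}=\tilde H_nT_{\rho_n}\tilde H_n^{-1}$. So we can choose $q_{n+1}$ satisfying \eqref{growth} and so large that, for all patterns,
$$|F_n^{\pm1}-F_{n-1}^{\pm1}|\leq2^{-n}\quad\text{on }\{x\in\mathbb C^2:|{\rm Im}\,x|\leq n\}.$$
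Then $F_n$ and $F_n^{-1}$ converge on every such strip, uniformly in $\varphi$. The limit $F_\varphi$ is an area-preserving real-analytic diffeomorphism. It is continuous in $\varphi$ because $F_n$ depends only on the first $n$ levels of $\varphi$.

Let $\Xi_n=\tilde H_nH_n^{-1}$. We have
$$d(\Xi_n,\Xi_{n-1})=d(\tilde H_{n-1}\tilde h_n,\tilde H_{n-1}h_n)\leq2^{-n},\qquad d(\Xi_n^{-1},\Xi_{n-1}^{-1})=d(H_{n-1}h_n,H_{n-1}\tilde h_n)\leq2^{-n}.$$
So $\Xi_n$ converges to a homeomorphism $\Xi$, and $H_nT_{\rho_{n+1}}H_n^{-1}=\Xi_n^{-1}F_n\Xi_n$ converges to $\Xi^{-1}F_\varphi\Xi$. This proves (b) and (d). Part (c) follows from \eqref{tail}, since $H_N^{-1}=h_{n,N}^{-1}H_n^{-1}$.

Finally, suppose $\nu\in\Z^2$ and $\nu\cdot\rho\in\Z$. The number $\nu\cdot(\rho-\rho_n)$ lies in $q_n^{-1}\Z$ and is $O(1/q_{n+1})$, so it vanishes for large $n$. Hence $\nu\cdot e_n=0$ for large $n$, and $\nu=0$.
\end{proof}

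\section{Singular points}\label{sec:sing}

A point $x$ is \textbf{singular} for $\varphi$ if $\pi_\varphi^{-1}(x)$ has more than one element. The singular points form a $T_\rho$-invariant $F_\sigma$ set $\Sigma_\varphi$.

\begin{lemma}\label{upper}
If $x\in\Sigma_\varphi$, there are symbols $c_n$ such that $|\chi_n(x)-c_n|\leq3r$ and $\varphi_n[c_{n-1},c_n]\neq0$ for all large $n$.
\end{lemma}
\begin{proof}
By Theorem \ref{limit}(c), the fiber over $x$ lies in the $H_n$-image of the closed ball of radius $2rw_n$ about $x$. If $h_n$ is the identity on this ball, the fiber has diameter at most $L_{n-1}w_n$, which tends to $0$. So for large $n$ the ball meets a box of some type $(c,c')$ with nonzero bump. Then $|\chi_n(x)-c'|\leq3r$ and $|\chi_{n-1}(x)-c|\leq13r$. Take $c_n$ to be the symbol nearest to $\chi_n(x)$.
\end{proof}

\begin{lemma}
Each $f_\varphi$ is minimal and uniquely ergodic. Hence $F_\varphi\in\mathcal M$.
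\end{lemma}
\begin{proof}
By Lemma \ref{upper} and Fatou's lemma, $\Sigma_\varphi$ has area at most $6r$. So it is null, by ergodicity of $T_\rho$. Every $f_\varphi$-invariant probability measure projects to Lebesgue measure, and almost every fiber is a single point. Thus the invariant measure is unique. It is Lebesgue measure, which has full support, so $f_\varphi$ is minimal.
\end{proof}

A factor map $\Phi$ from $f_\varphi$ to $f_\psi$ \textbf{lies over} $t\in\T^2$ if $\pi_\psi\Phi=\pi_\varphi+t$. By Theorem \ref{limit}, any uniform limit of maps $H^\psi_nT_{t_n}(H_n^\varphi)^{-1}$ with $t_n\to t$ is a factor map over $t$.

\begin{lemma}\label{over}
Every factor map $\Phi$ from $f_\varphi$ to $f_\psi$ lies over some $t$, and then $\Sigma_\psi-t\subset\Sigma_\varphi$.
\end{lemma}
\begin{proof}
The map $\pi_\psi\Phi-\pi_\varphi$ is continuous and $f_\varphi$-invariant, so it is a constant $t$. Being surjective, $\Phi$ maps $\pi_\varphi^{-1}(x-t)$ onto $\pi_\psi^{-1}(x)$.
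\end{proof}

\begin{lemma}\label{shift}
For every sequence $k_n\in Z_n$ there is $t\in\T^2$ with the following property. If $\psi_n[c+k_{n-1},c'+k_n]=\varphi_n[c,c']$ for all large $n$ and all $c,c'$, then there is a conjugacy from $f_\varphi$ to $f_\psi$ over $t$.
\end{lemma}
\begin{proof}
Regard $k_n$ as an integer in $[0,B_n)$. Put $t_n=\sum_{i\leq n}k_iw_ie_i$ and $t=\lim t_n$. Since $Q_i\mid q_j$ for $i<j$, we have $\chi_{n-1}(t_n)=k_{n-1}$ and $\chi_n(t_n)=k_n$. Hence $h_n^\psi T_{t_n}=T_{t_n}h_n^\varphi$ for large $n$, and
$$\Phi_n:=H_n^\psi T_{t_n}(H_n^\varphi)^{-1}=H_{n-1}^\psi T_{t_n}(H_{n-1}^\varphi)^{-1}.$$
So $d(\Phi_n^{\pm1},\Phi_{n-1}^{\pm1})\leq L_{n-1}/q_n$, and $\Phi_n$ converges to a homeomorphism.
\end{proof}

The next lemma says that a chain of ramps carries a digit from a fine scale to a coarse one.

\begin{lemma}\label{amplify}
Let $l<N$, let $c_l,\dots,c_N$ be symbols, and let $b_l,\dots,b_N\in[2\delta,4\delta]$. Suppose that $\chi_N(x)=c_N+b_N$ and that for $l<n\leq N$,
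$$\varphi_n[c_{n-1},c_n]=\ramp_{v_n},\qquad |\chi_{n-1}(x)-(c_{n-1}+b_{n-1}-b_n+v_n)|\leq4\eps_n.$$
Then $|\chi_l(h_{l,N}x)-c_l-b_l|\leq5\sum_{n>l}\eps_n$.
\end{lemma}
\begin{proof}
We show $|A_n-c_n-b_n|\leq5\sum_{i>n}\eps_i$ by downward induction, starting from $n=N$. If this holds for $n>l$, then $A_n-c_n\in[\delta,5\delta]$, so $\varphi_n(c_{n-1},A_n)=A_n-c_n-v_n$. By \eqref{rec}, the numbers $A_{n-1}-c_{n-1}-b_{n-1}$ and $A_n-c_n-b_n$ differ by at most $5\eps_n$.
\end{proof}

\begin{lemma}\label{lower}
If $\varphi_n[c_{n-1},c_n]=\ramp_0$ for all $n>l$, then there is $x\in\Sigma_\varphi$ with $|\chi_n(x)-c_n|\to0$.
\end{lemma}
\begin{proof}
By \eqref{digits}, take $x$ with $|\chi_{n-1}(x)-c_{n-1}|\leq2\eps_n$ for $n>l$. For $b\in\{2\delta,4\delta\}$ and $N>l$, move $x$ by at most $w_N$ along $e_N$ to a point $x_{N,b}$ with $N$-th digit $c_N+b$. Let $p_b$ be a limit point of $H_Nx_{N,b}$. By Theorem \ref{limit}(c), $\pi_\varphi(p_b)=x$. By Lemma \ref{amplify} with all $b_n=b$, the digit $\chi_l(H_l^{-1}p_b)$ is within $\delta/2$ of $c_l+b$. So $p_{2\delta}\neq p_{4\delta}$.
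\end{proof}

\section{Proof of the reduction from analytic quasi-orders}\label{sec:qo}

Let $J=\bigcup_m2^m\times\Z^m$. The group $\Z^\omega$ acts on $J$ by $(u,s)+\beta=(u,s+\beta|m)$. Assign distinct powers of two $\ell(u)$ to the finite binary words $u$.

For each $n$ choose distinct primes $p_{n,*},p_{n,0},\dots,p_{n,n-1}$ greater than $n$, and let $B_n$ be their product. For $j=(u,s)$ of length $m\leq n$, consider the nonempty set of symbols
$$\{c\in Z_n:\ c\equiv\ell(u)\bmod p_{n,*},\ \ c\equiv s(i)\bmod p_{n,i}\text{ for }i<m\}.$$
For two distinct elements of $J$, these sets are disjoint when $n$ is large. Let $C_n(j)$ be this set for $n\geq n_j$, and let $C_n(j)=\emptyset$ for $n<n_j$. Choosing the integers $n_j\geq m$ successively along an enumeration of $J$, we arrange that for each $n$ the sets $C_n(j)$ are pairwise disjoint.

Take $\mathcal B_n=\{0,\ramp_0\}$. For $S\subset J$ define a pattern by
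$$\varphi^S_n[c,c']=\begin{cases}\ramp_0&\text{if }(c,c')\in C_{n-1}(j)\times C_n(j)\text{ for some }j\in S,\\0&\text{otherwise.}\end{cases}$$
Each level involves finitely many $j$, so $S\mapsto\varphi^S$ is continuous. We write $f_S$, $\pi_S$, $H_n^S$ and so on, and abbreviate $\{j\}$ to $j$. Let $W(j)$ be the set of $x$ such that $\chi_n(x)$ is within $3r$ of $C_n(j)$ for all large $n$. These sets are pairwise disjoint. In Lemma \ref{upper}, consecutive symbols must belong to the same $j$, so
\begin{equation}\label{W}
\Sigma_S\subset\bigcup_{j\in S}W(j).
\end{equation}

\begin{lemma}\label{delete}
If $S\subset S'$, there is a factor map $\Phi_{S',S}$ from $f_{S'}$ to $f_S$ over $0$. It is injective on $\pi_{S'}^{-1}(x)$ whenever $x\in W(j)$ and $j\in S$.
\end{lemma}
\begin{proof}
Put $\Phi_n=H_n^S(H_n^{S'})^{-1}$. For $n\geq2$ and $p=H_n^{S'}y$ we have
$$\Phi_n(p)=H_{n-1}^S(h_n^Sy),\qquad\Phi_{n-1}(p)=H^S_{n-1}(h_n^{S'}y).$$
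These points agree unless $y$ lies in a box of type $(c,c')\in C_{n-1}(i)\times C_n(i)$ with $i\in S'\setminus S$. In that case $h_n^Sy$ and $h_n^{S'}y$ lie in the same box, so their $(n-1)$-th digits are within $12r$ of $c$. As $i\notin S$, all the bumps $\varphi^S_{n-1}[\,\cdot\,,c]$ vanish. Thus $h^S_{n-1}$ fixes both points, and
$$d(\Phi_n,\Phi_{n-1})\leq L_{n-2}w_{n-1}.$$
This is summable, so $\Phi_n$ converges to a factor map over $0$.

Now let $x\in W(j)$ with $j\in S$. There is $N$ such that for $n>N$ and every $p\in\pi_{S'}^{-1}(x)$, the point $y=(H_n^{S'})^{-1}p$ has $n$-th digit within $5r$ of $C_n(j)$. Then $y$ is in no box of the above kind. So on this fiber the limit equals the homeomorphism $\Phi_N$.
\end{proof}

\begin{lemma}\label{translate}
For all $S\subset J$ and $\beta\in\Z^\omega$, the maps $f_S$ and $f_{S+\beta}$ are conjugate.
\end{lemma}
\begin{proof}
Consider the fibered product
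$$Y_S=\{(x,(p_j)_{j\in S}):\pi_j(p_j)=x\text{ for all }j\in S\},$$
with the map $T_\rho\times\prod_{j\in S}f_j$. The map $p\mapsto(\pi_S(p),(\Phi_{S,j}(p))_{j\in S})$ from $\T^2$ to $Y_S$ is continuous and equivariant. We check that it is bijective over each $x$. If $x$ is in no $W(j)$ with $j\in S$, both fibers are single points by \eqref{W}. Otherwise $x$ is in exactly one such $W(j)$. Then the fiber of $Y_S$ is a copy of $\pi_j^{-1}(x)$, and $\Phi_{S,j}$ maps $\pi_S^{-1}(x)$ bijectively onto it. So $f_S$ is conjugate to the system on $Y_S$.

Define $k_n\in Z_n$ by $k_n\equiv0\bmod p_{n,*}$ and $k_n\equiv\beta(i)\bmod p_{n,i}$ for $i<n$. For each $j$ we have $C_n(j)+k_n=C_n(j+\beta)$ for large $n$. Lemma \ref{shift} gives conjugacies from $f_j$ to $f_{j+\beta}$, all over the same $t$. Their product with $T_t$ is a conjugacy from $Y_S$ to $Y_{S+\beta}$.
\end{proof}

\begin{theorem}\label{sets}
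Let $S,S'\subset J$, and suppose that two elements of $S$ have different first coordinates. Then $f_S\preceq f_{S'}$ if and only if $S+\beta\subset S'$ for some $\beta\in\Z^\omega$.
\end{theorem}
\begin{proof}
($\Leftarrow$) Combine Lemmas \ref{delete} and \ref{translate}.

($\Rightarrow$) By Lemma \ref{over} there is $t$ with $\Sigma_S-t\subset\Sigma_{S'}$. Let $k_n$ be a symbol nearest to $\chi_n(-t)$.

Let $j=(u,s)\in S$, and choose $c_n\in C_n(j)$ for $n\geq n_j$. Lemma \ref{lower} gives $x\in\Sigma_S$ with $|\chi_n(x)-c_n|\to0$. By \eqref{W}, $x-t\in W(j')$ for some $j'=(u',s')\in S'$. It follows that
$$c_n+k_n\in C_n(j')\quad\text{for all large }n.$$
In particular $k_n\equiv\ell(u')-\ell(u)\bmod p_{n,*}$ for large $n$. Since $p_{n,*}\to\infty$, the integer $\ell(u')-\ell(u)$ is the same for all $j\in S$. A nonzero integer is a difference of two powers of two in at most one way, and $u$ takes at least two values. So this integer is $0$, and $u'=u$.

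Likewise, for $i$ less than the length of $u$, we have $k_n\equiv s'(i)-s(i)\bmod p_{n,i}$ for large $n$. Hence $\beta(i)=s'(i)-s(i)$ does not depend on $j$. Put $\beta(i)=0$ if no element of $S$ has length greater than $i$. Then $j+\beta=j'\in S'$ for every $j\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\mathcal T$ from Theorem \ref{normal}. For $x\in2^\omega$, let
$$S(x)=\bigcup_m\{(u,s)\in2^m\times\omega^m:(u,x|m,s)\in\mathcal T\},$$
and let $F_x$ be the real-analytic model of $f_{S(x)}$. The map $x\mapsto F_x$ is continuous. By (ii), $S(x)$ contains $(x|m,0)$ for every $m$, so Theorem \ref{sets} applies.

If $\beta$ witnesses $xRy$, then $S(x)+\beta\subset S(y)$ by (iii). Conversely, suppose $S(x)+\beta\subset S(y)$ with $\beta\in\Z^\omega$. Then $(x|m,y|m,\beta|m)\in\mathcal T$ for all $m$. So $\beta\in\omega^\omega$, and $xRy$ by (i).
\end{proof}

\section{Proof of the reduction from abelian group actions}\label{sec:ab}

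Let an abelian Polish group $\Gamma$ act on a Polish space $X$. By \cite[Theorem 5.2.1]{BK}, a Borel action becomes continuous for a suitable Polish topology with the same Borel sets, so we assume continuity. Fix a compatible invariant metric on $\Gamma$, which is necessarily complete, and write $|g|$ for the distance from $g$ to $0$.

Let $(U_i)_{i\geq1}$ be a basis of $X$. As in the construction of universal actions in \cite{BK}, we code $z\in X$ by the $1$-Lipschitz functions
$$\Theta_i^z(g)=\min(1,\inf\{|g-g'|:g'z\in U_i\}).$$
They are Borel in $z$ and satisfy $\Theta_i^{az}(g)=\Theta_i^z(g+a)$. They determine $z$: if $z\in U_i$ and $z'\notin\overline{U_i}$, then $\Theta_i^z(0)=0<\Theta_i^{z'}(0)$.

\subsection{Approximation by finite cyclic groups}
Let $(\gamma_i)_{i\geq0}$ be dense in $\Gamma$. Regard $\Z^n$ as a subgroup of $\Z^{n+1}$. Put $M_n=2^{n(n+2)}$, and for $u\in\Z^n$ let
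$$\sigma u=\sum_{i<n}u_i\gamma_i\in\Gamma,\qquad\iota_nu=\sum_{i<n}u_i2^{(n+2)i}\in\Z/M_n\Z.$$
The homomorphism $\iota_n$ is injective on $\{|u|_\infty\leq2^n\}$. Define
\begin{align*}
V_n(c,c')&=\min\big(1,\inf\{|\sigma u-\sigma u'|+2^{1-n}|u|_\infty+2^{-n}|u'|_\infty:\iota_{n-1}u=c,\ \iota_nu'=c'\}\big),\\
G^z_{n,i}(c)&=\min\big(1,\inf\{\Theta_i^z(\sigma u)+2^{-n}|u|_\infty:\iota_nu=c\}\big).
\end{align*}
The function $V_n$ is even and subadditive, and $V_n(0,0)=0$.

\begin{lemma}\label{finite}
Two points $z,z'$ lie in the same orbit if and only if there are $k_n\in\Z/M_n\Z$ such that
\begin{equation}\label{two}
\sum_nV_n(k_{n-1},k_n)<\infty\qquad\text{and}\qquad\max_{c,\ i\leq2n}|G^{z'}_{n,i}(c+k_n)-G_{n,i}^z(c)|\to0.
\end{equation}
\end{lemma}
\begin{proof}
($\Rightarrow$) Let $z=az'$. Choose $u_n\in\Z^n$, each zero or a basis vector, so that $\sigma u_n\to a$ and $\sum|\sigma u_n-\sigma u_{n-1}|<\infty$. For this, take a sequence of $\gamma_i$ converging rapidly to $a$ and repeat its terms as needed. Put $k_n=\iota_nu_n$. The series in \eqref{two} converges. Substituting $u+u_n$ for $u$ shows that the maximum is at most $|\sigma u_n-a|+2^{-n}$.

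($\Leftarrow$) For large $n$ we have $V_n(k_{n-1},k_n)<1$. So $k_n$ has a unique preimage $u_n$ with $|u_n|_\infty\leq2^n$, and the infimum is attained at $(u_{n-1},u_n)$. Hence $2^{-n}|u_n|_\infty\to0$, and $\sigma u_n$ converges to some $a$. Fix $i$ and $u\in\bigcup_m\Z^m$. Preimages of norm greater than $2^n$ do not affect the value of $G_{n,i}$, so
$$G_{n,i}^z(\iota_nu)\to\Theta_i^z(\sigma u),\qquad G_{n,i}^{z'}(\iota_nu+k_n)\to\Theta_i^{z'}(\sigma u+a).$$
Thus $\Theta^z_i$ and $\Theta_i^{az'}$ agree on a dense set for every $i$, and $z=az'$.
\end{proof}

Take $B_n=(2n+1)M_n$ and identify $Z_n$ with $\Z/M_n\Z\times\Z/(2n+1)\Z$. We write symbols as $(c,i)$ with $0\leq i\leq2n$. A symbol $(c,0)$ is called \textbf{main} and is identified with $c$. Define
$$\varphi_n^z[(c,i),(c',i')]=\begin{cases}\ramp_v,\quad v=\delta V_n(c,c'),&\text{if }i'=0,\\ \plat_v,\quad v=\delta2^{-n}\lfloor2^nG^z_{n,i'}(c')\rfloor,&\text{if }i'\neq0.\end{cases}$$
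As $z$ varies, finitely many bumps occur at level $n$; they form $\mathcal B_n$. The map $z\mapsto\varphi^z$ is Borel. Write $f_z$ for $f_{\varphi^z}$. By Theorem \ref{limit}(d), Theorem \ref{abelian} follows from Theorems \ref{forward} and \ref{backward} below.

\subsection{From orbits to conjugacies}

\begin{lemma}\label{stable}
Let $\varphi,\psi$ be patterns, and let $\eta_n,\xi_n\geq0$ satisfy $\eta_n\to0$ and $\sum\xi_n<\infty$. Suppose that
$$|\varphi_n(c,b)-\psi_n(c,b')|\leq\max(|b-b'|,\eta_n)+\xi_n$$
for all $n,c,b,b'$. Then $f_\varphi$ and $f_\psi$ are conjugate.
\end{lemma}
\begin{proof}
By symmetry it is enough to show that $\Phi_N=H_N^\psi(H_N^\varphi)^{-1}$ is uniformly Cauchy. Let $1\leq l\leq m<N$. Let $\varphi'$ agree with $\psi$ up to level $m$ and with $\varphi$ afterwards. Then $d(\Phi_N,\Phi_m)=d(H_N^\psi,H_N^{\varphi'})$.

Fix $x$, and let $A_n$ and $A_n'$ be the numbers in \eqref{rec} for $\psi$ and $\varphi'$. Put
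$$D_n=\sup_{i>m}\eta_i+\sum_{i>\max(m,n)}\xi_i+2\sum_{i>n}\eps_i.$$
We claim that $|A_n-A_n'|\leq D_n$ whenever $\|\chi_n(x)\|\leq3r$. This is clear for $n=N$. Assume the claim for $n$, and let $\chi_{n-1}(x)$ be within $3r$ of a symbol $c$. By \eqref{rec},
$$|A_{n-1}-A'_{n-1}|\leq2\eps_n+|\psi_n(c,A_n)-\varphi'_n(c,A_n')|.$$
If $\|\chi_n(x)\|>3r$, the last term vanishes by \eqref{tail}. Otherwise it is at most $D_n+\xi_n$ when $n>m$, and at most $D_n$ when $n\leq m$. This proves the claim.

Let $y=h^\psi_{l,N}x$ and $y'=h^{\varphi'}_{l,N}x$. We must bound $d(H_l^\psi y,H_l^\psi y')$. If $\|\chi_l(x)\|>3r$, then $h_l^\psi$ fixes $y$ and $y'$, and the distance is at most $L_{l-1}w_l$. Otherwise $y$ and $y'$ differ by at most $w_lD_l$ along $e_l$. By (3) and \eqref{tail}, they differ by at most $8rw_{l+1}\leq D_l$ along $e_{l+1}$. So the distance is at most $L_lD_l$. In both cases \eqref{growth} gives
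$$d(\Phi_N,\Phi_m)\leq10^{-l}+L_l\Big(\sup_{i>m}\eta_i+\sum_{i>m}\xi_i\Big).$$
Choose $l$ large and then $m$ large.
\end{proof}

\begin{theorem}\label{forward}
If $z$ and $z'$ lie in the same orbit, then $f_z$ and $f_{z'}$ are conjugate.
\end{theorem}
\begin{proof}
Take $k_n$ as in \eqref{two}, regarded as main symbols. By Lemma \ref{shift} we may replace $\varphi^z$ by its shift $\varphi$ under $(k_n)$. The patterns $\varphi$ and $\psi=\varphi^{z'}$ have their ramps in the same places. By subadditivity, the parameters of corresponding ramps differ by at most $\xi_n=\delta V_n(k_{n-1},k_n)$. Those of the other bumps differ by at most some $\eta_n\to0$. We have
$$|\ramp_v(b)-\ramp_{v'}(b')|\leq|b-b'|+|v-v'|,\qquad|\plat_v(b)-\plat_{v'}(b')|\leq\max(|b-b'|,|v-v'|).$$
This gives the hypothesis of Lemma \ref{stable} when $b$ and $b'$ are within $r$ of the same symbol. Otherwise $\varphi_n(c,\cdot)$ and $\psi_n(c,\cdot)$ have a common zero on a shortest arc from $b$ to $b'$, and the difference is at most $|b-b'|$.
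\end{proof}

\subsection{From conjugacies to orbits}

\begin{theorem}\label{backward}
If $f_{z'}\preceq f_z$, then $z$ and $z'$ lie in the same orbit.
\end{theorem}
\begin{proof}
We use primes for the objects attached to $z'$. Let $\Phi$ be a factor map from $f_z$ to $f_{z'}$, lying over $t$. Write $\chi_n(t)=k_n+\theta_n$ with $k_n\in Z_n$ and $|\theta_n|\leq1/2$. Lemma \ref{lower} with $c_n=0$ gives a point of $\Sigma'$ whose digits tend to $0$. By Lemmas \ref{over} and \ref{upper}, $|\theta_n|\leq4r$ for large $n$. We will verify \eqref{two}.

\smallskip
\textbf{Step 1.} \emph{For every $\epsilon>0$, the following holds for all large $m$, all $N>m$ and all $x$. Put $y=h_{m,N}x+t$ and $y'=h'_{m,N}(x+t)$. If $\chi_m(y)$ and $\chi_m(y')$ lie in $c+[2\delta,4\delta]$ for a main symbol $c$, then $|\chi_m(y)-\chi_m(y')|<\epsilon$.}

We first show that $d(\Phi H_n,H_n'T_t)\to0$. Given $x$, move it by at most $w_{n+1}$ along $e_{n+1}$ to a point $\bar x$ such that $\|\chi_{n+1}(\bar x)\|$ and $\|\chi_{n+1}(\bar x+t)\|$ both exceed $3r$. Let $p\in\pi^{-1}(\bar x)$. The point $H_{n+1}^{-1}p$ is within $2rw_{n+1}$ of $\bar x$, so $h_{n+1}$ fixes it. Hence $d(p,H_nx)\leq2L_nw_{n+1}$. In the same way $d(\Phi p,H_n'(x+t))\leq2L_nw_{n+1}$. The assertion follows from the uniform continuity of $\Phi$.

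Applying it at levels $m$ and $N$, we see that $H'_my$ and $H'_my'=H_N'(x+t)$ are both close to $\Phi H_Nx$. So $d(H_m'y,H_m'y')\leq\tau_m$, where $\tau_m\to0$ does not depend on $N$ or $x$.

Choose main symbols $c_0,\dots,c_m=c$, and write $\varphi'_n[c_{n-1},c_n]=\ramp_{v_n}$. By \eqref{digits}, take $x_*$ with $|\chi_{n-1}(x_*)-c_{n-1}-v_n|\leq2\eps_n$ for $1\leq n\leq m$. Adding $\lambda\in\Lambda_{m+1}$ to $x$ adds $\lambda$ to $y$ and $y'$, and does not change their $m$-th digits. So we may assume $d(x+t,x_*)\leq1/q_m$. Then $y$ and $y'$ are within $2/q_m$ of $x_*$, and Lemma \ref{amplify} applies to each of them with constant $b_n$. Since $h'_{l,m}=(H_l')^{-1}H_m'$, we obtain for every $l<m$
$$|\chi_m(y)-\chi_m(y')|\leq Q_lL_l\tau_m+10\sum_{n>l}\eps_n.$$
Choose $l$ large and then $m$ large.

\smallskip
\textbf{Step 2.} \emph{The symbols $k_n$ are main for large $n$, the second condition in \eqref{two} holds, and $\theta_n\to0$.}

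Put $\Delta_m(b)=\varphi'_{m+1}(0,b+\chi_{m+1}(t))-\varphi_{m+1}(-k_m,b)$. Given $b$, choose $x$ with
$$\chi_{m+1}(x)=b,\qquad\chi_m(x)=-k_m-\theta_m+3\delta-\varphi_{m+1}(-k_m,b).$$
For large $m$ and $N=m+1$, property (4) gives $\chi_m(y)=3\delta$ and $\chi_m(y')=3\delta+\Delta_m(b)$. Let $0<\epsilon\leq\delta$. By Step 1, $|\Delta_m|$ omits the value $\epsilon$ when $m$ is large. It is continuous on a circle, and it has a zero because the bumps have small support. Hence $\sup|\Delta_m|\to0$.

So the functions $\varphi_n[-k_{n-1},c]$ and $\varphi_n'[0,c+k_n](\,\cdot+\theta_n)$ differ by $o(1)$, uniformly in $c\in Z_n$. Compare their maxima. The maximum of $\plat_v$ is $v\leq\delta$, and that of $\ramp_v$ is $5\delta-v/2>4\delta$. Taking $c=0$ shows that $k_n$ is main for large $n$. Taking $c$ not main gives the second condition in \eqref{two}. Finally, for $c=0$ the parameters of the two ramps differ by $o(1)$. As $\ramp_v$ has its peak at $5\delta+v/2$, with slopes $\pm1$, this forces $\theta_n\to0$.

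\smallskip
\textbf{Step 3.} \emph{The first condition in \eqref{two} holds.}

We consider only indices so large that $k_n$ is main. Let $(c_n)$ be any sequence of main symbols, and put
$$v_n=\delta V_n(c_{n-1},c_n),\qquad v_n'=\delta V_n(c_{n-1}+k_{n-1},c_n+k_n),\qquad s_n=\theta_n+v_n-v_n'.$$
The comparison of maxima in Step 2, with $c=-k_n$, shows that $V_n(k_{n-1},k_n)\to0$. So $s_n\to0$ by subadditivity.

We claim that $\sum s_n$ converges. Otherwise there are $0<\epsilon<\delta/4$ and arbitrarily large $m<N$ with $|\sum_{m<i\leq N}s_i|\geq\epsilon$. Take $m$ maximal for the given $N$. Then $|\sum_{n<i\leq N}s_i|\leq2\epsilon$ for $m\leq n\leq N$. By \eqref{digits}, choose $x$ with
$$\chi_N(x)=c_N+3\delta,\qquad|\chi_{n-1}(x)-c_{n-1}-v_n|\leq2\eps_n\quad(m<n\leq N).$$
Apply Lemma \ref{amplify} to $\varphi$ and $x$, with the symbols $c_n$ and $b_n=3\delta$. Apply it also to $\varphi'$ and $x+t$, with the symbols $c_n+k_n$ and
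$$b_n=3\delta+\theta_n+\sum_{n<i\leq N}s_i\in[2\delta,4\delta].$$
This is allowed because $b_{n-1}-b_n+v_n'=\theta_{n-1}+v_n$. As $m\to\infty$, we get
$$\chi_m(y)=c_m+k_m+3\delta+o(1),\qquad\chi_m(y')=c_m+k_m+3\delta+\sum_{m<i\leq N}s_i+o(1).$$
This contradicts Step 1, applied with $\epsilon/2$, and proves the claim.

For $c_n=0$ we have $s_n=\theta_n-\delta V_n(k_{n-1},k_n)$. For $c_n=-k_n$ we have $s_n=\theta_n+\delta V_n(k_{n-1},k_n)$. Both series converge, so their difference does. After changing finitely many $k_n$ to $0$, we have \eqref{two}, and Lemma \ref{finite} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).
\bibitem{BK} H. Becker and A. S. Kechris, \emph{The descriptive set theory of Polish group actions}, Cambridge University Press, 1996.
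\bibitem{BT} P. Berger and D. Turaev, \emph{Generators of groups of Hamiltonian maps}, preprint, 2022.
\bibitem{Dai1} X. Dai, W. Deng, Y. Shi, T. Wu and Y. Yang, \emph{The Borel complexity of conjugacy for Cantor minimal systems}, arXiv:2609.12031.
\bibitem{Dai2} X. Dai, W. Deng, Y. Shi, T. Wu and Y. Yang, \emph{The Borel complexity of conjugacy for minimal compact systems}, arXiv:2612.11836.
\bibitem{DGKKK} K. Deka, F. Garc\'ia-Ramos, K. Kasprzak, P. Kunde and D. Kwietniak, \emph{The conjugacy and flip conjugacy problem for Cantor minimal systems}, arXiv:2609.14656.
\bibitem{FLR} V. Ferenczi, A. Louveau and C. Rosendal, \emph{The complexity of classifying separable Banach spaces up to isomorphism}, J. London Math. Soc. 79 (2009).
\bibitem{FW} M. Foreman and B. Weiss, \emph{Measure preserving diffeomorphisms of the torus are unclassifiable}, J. Eur. Math. Soc. 24 (2022).
\bibitem{Jager} T. J\"ager, \emph{Linearization of conservative toral homeomorphisms}, Invent. Math. 176 (2009).
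\bibitem{LR} A. Louveau and C. Rosendal, \emph{Complete analytic equivalence relations}, Trans. Amer. Math. Soc. 357 (2005).
\bibitem{Matui} H. Matui, \emph{Dimension groups of topological joinings and non-coalescence of Cantor minimal systems}, Pacific J. Math. 204 (2002).
\bibitem{Peng1} B. Peng, \emph{Anti-classification results for conjugacy of diffeomorphisms on manifolds}, arXiv:2505.09491.
\bibitem{Peng2} B. Peng, \emph{An anti-classification theorem for minimal homeomorphisms on the torus}, arXiv:2512.24031.
\bibitem{Solecki} S. Solecki, \emph{Equivalence relations induced by actions of Polish groups}, Trans. Amer. Math. Soc. 347 (1995).
\bibitem{WY} J. Wang and H. Yang, \emph{A question of Norton--Sullivan in the analytic case}, arXiv:1809.07284.
\bibitem{WZ} J. Wang and Z. Zhang, \emph{The rigidity of pseudo-rotations on the two-torus and a question of Norton--Sullivan}, arXiv:1708.02529.
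\end{thebibliography}

\end{document}
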